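\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}[definition]{Problem}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{claim}[definition]{Claim}

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Stronger bounds on the number of $r$-cliques in graphs\\ without a complete $r$-partite subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Balogh, Jiang and Luo proved that an $n$-vertex $K_{s_1,\ldots,s_r}$-free graph has $o(n^{r-1/(s_1\cdots s_{r-1})})$ cliques of size $r$, where $r\ge3$ and $s_1\le\dots\le s_r$. We save a factor of $\exp(c(\log n)^{1/3})$ whenever $s_{r-1}\ge2$. Previously, a logarithmic saving was known for $K_{1,s,t}$. For equal parts of size $s$ with $\sqrt{\log n}\le s\le c\log n$, we show that the maximum number of $r$-cliques is $n^{r-\Theta(1/s)}$. This follows from a version of Nikiforov's blow-up theorem with the optimal dependence on the density, which we prove for every graph. Both proofs use the positivity argument of Kelley and Meka and avoid the removal lemma.
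\end{abstract}

\section{Introduction}

Given graphs $F$ and $H$, let $\ex(n,F,H)$ denote the largest number of copies of $F$ in an $H$-free graph with $n$ vertices. This \emph{generalized Tur\'an number}, first studied systematically by Alon and Shikhelman~\cite{AS}, is the usual Tur\'an number when $F=K_2$. For $F=K_r$ it has order $n^r$ if $\chi(H)>r$, while for $\chi(H)=r$ even the exponent is usually unknown.

We study the case of the complete $r$-partite graph $H=K_{s_1,\ldots,s_r}$, where $r\ge3$ and $s_1\le\dots\le s_r$. Throughout, $P=s_1s_2\cdots s_{r-1}$ and logarithms are natural. Erd\H{o}s's theorem on complete partite hypergraphs~\cite{Erdos}, applied to the hypergraph of $r$-cliques, gives the bound $O(n^{r-1/P})$. Extending a result of Mubayi and Mukherjee~\cite{MM} on $K_{1,s,t}$, Balogh, Jiang and Luo~\cite{BJL} showed that
\begin{equation}\label{eq:BJL}
\ex(n,K_r,K_{s_1,\ldots,s_r})=o\big(n^{r-1/P}\big);
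\end{equation}
see also Basu, R\"odl and Zhao~\cite{BRZ}. These proofs use removal lemmas, so the saving they give grows extremely slowly. Calbet and Goenka~\cite{CG} later found a direct argument for $r=3$ and $s_1=1$, which gives
\[
\ex(n,K_3,K_{1,s,t})=O\big(n^{3-1/s}(\log n)^{-1+1/s}\big)\qquad(2\le s\le t).
\]
In the other direction, Goenka~\cite{Goenka} recently showed that $\ex(n,K_3,K_{1,2,2})\ge n^{2.0002}$ for large $n$.

Our first theorem saves more than any power of $\log n$, and it applies to every $r$.

\begin{theorem}\label{thm:fixed}
Let $r\ge3$ and let $s_1\le\dots\le s_r$ be positive integers with $s_{r-1}\ge2$. There is $c>0$ such that, for all sufficiently large $n$,
\[
\ex(n,K_r,K_{s_1,\ldots,s_r})\le n^{r-1/P}\exp\big(-c(\log n)^{1/3}\big).
\]
\end{theorem}

\noindent
The only graphs left out are $K_{1,\ldots,1,t}$. For $K_{1,1,2}$ the question is equivalent to the $(6,3)$-problem of Ruzsa and Szemer\'edi~\cite{RS}, and we do not improve~\eqref{eq:BJL} there.

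For equal parts of size $s$, the exponent in~\eqref{eq:BJL} is $r-1/s^{r-1}$, whereas random graphs suggest $r-\Theta(1/s)$. We cannot decide between the two for fixed $s$, but we can when $s$ grows with $n$. Let $F[s]$ be the graph obtained from $F$ by replacing each vertex with $s$ independent vertices and each edge with a complete bipartite graph.

\begin{theorem}\label{thm:blowup}
For every graph $F$ on $r$ vertices there is $C\ge2$ with the following property. Let $0<\gamma\le1/2$, let $s$ be a positive integer, and let
\[
n\ge\gamma^{-C\max\{s,\,\log(1/\gamma)\}}.
\]
Then every $n$-vertex graph with at least $\gamma n^r$ labelled copies of $F$ contains $F[s]$.
\end{theorem}

Nikiforov~\cite{Nik1,Nik2} proved that, for fixed $\gamma$ and large $n$, one can take $s=\lfloor c_F(\gamma)\log n\rfloor$ with $c_F(\gamma)$ polynomial in $\gamma$. The constant was improved by R\"odl and Schacht~\cite{RoSc}, by Fox, Luo and Wigderson~\cite{FLW}, and by Fox, Wigderson and Zhou~\cite{FWZ}, who obtained $c_F(\gamma)\ge\gamma^{1/2+o(1)}$. If $F$ has an edge, random graphs show that $c_F(\gamma)=O(1/\log(1/\gamma))$. This order has been conjectured to be correct, and Gir\~ao, Hunter and Wigderson~\cite{GHW} proved it for triangle-free $F$. Theorem~\ref{thm:blowup} proves it for every $F$.

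The matching construction for cliques is standard, and we include it for completeness.

\begin{proposition}\label{prop:lower}
For $n\ge r\ge3$ and $s\ge2$, we have $\ex(n,K_r,K_r[s])\ge\frac12\binom nr n^{-2r/s}$.
\end{proposition}

\noindent
Applying Theorem~\ref{thm:blowup} with $F=K_r$ and $\gamma=n^{-1/(Cs)}$, together with Proposition~\ref{prop:lower}, we obtain
\begin{equation}\label{eq:tight}
\ex(n,K_r,K_{s,\ldots,s})=n^{r-\Theta_r(1/s)}\qquad\text{for }\sqrt{\log n}\le s\le\frac{\log n}{C}.
\end{equation}

\section{Proofs}

We write $y_+=\max\{y,0\}$ and $[k]=\{1,\ldots,k\}$. Norms of functions are taken with respect to probability measures, and a product of probability spaces carries the product measure. An \emph{ordered clique} is a sequence of pairwise adjacent vertices.

\subsection{A counting lemma}

Both upper bounds rest on one principle: if the normalized common neighbourhoods of tuples are rarely too large, then they are also rarely too small. This is the positivity argument of Kelley and Meka~\cite{KM}. It was transferred to graphs by Kelley, Lovett and Meka~\cite{KLM} and extended to larger patterns by Filmus, Hatami, Hosseini and Kelman~\cite{FHHK}. We prove the form that we need.

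Let $Z,X_1,\ldots,X_k$ be finite probability spaces and let $g_i\colon X_i\times Z\to[0,\infty)$ for $i\in[k]$. For a sequence $I=(i_1,\ldots,i_t)$ of elements of $[k]$, with repetitions allowed, put $|I|=t$ and define a function on $X_{i_1}\times\dots\times X_{i_t}$ by
\begin{equation}\label{eq:W}
W_I(x_1,\ldots,x_t)=\E_z\prod_{l=1}^t g_{i_l}(x_l,z).
\end{equation}

\begin{lemma}\label{lem:count}
Let $p\ge2k-1$ be an odd integer. Suppose that $\|W_{(i)}-1\|_p\le\varepsilon$ for all $i\in[k]$, and that $\|(W_I-1)_+\|_p\le\varepsilon$ whenever $2\le|I|\le2k-2$. Then
\[
\|W_{(1,\ldots,k)}-1\|_{p-2k+2}\le8^{k-1}\varepsilon .
\]
\end{lemma}

\begin{proof}
For real functions $A(y,z)$ and $B(x,z)$, let $(A\circ B)(y,x)=\E_zA(y,z)B(x,z)$. For every positive integer $u$,
\[
\E(A\circ B)^u=\E_{z_1,\ldots,z_u}\Big[\Big(\E_y\prod_{l=1}^uA(y,z_l)\Big)\Big(\E_x\prod_{l=1}^uB(x,z_l)\Big)\Big].
\]
In particular $\E(A\circ A)^u\ge0$. This and the Cauchy--Schwarz inequality give, respectively,
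\begin{align}
\|A\circ A\|_u&\le2\|(A\circ A)_+\|_u&&\text{for odd }u,\label{eq:odd}\\
\|A\circ B\|_u^2&\le\|A\circ A\|_u\,\|B\circ B\|_u&&\text{for even }u.\label{eq:even}
\end{align}

Put $w_j=W_{(1,\ldots,j)}$ and $\varepsilon_j=8^{j-1}\varepsilon$. We show by induction that $\|w_j-1\|_{p-2j+2}\le\varepsilon_j$. The case $j=1$ is a hypothesis. Suppose that the bound holds for some $j<k$, and let $u=p-2j+2$, which is odd and at least $3$. For $y=(x_1,\ldots,x_j)$, let
\[
A(y,z)=\prod_{i\le j}g_i(x_i,z)-1,\qquad B=g_{j+1}-1.
\]
Then
\[
(A\circ A)(y,y')=\big(W_{(1,\ldots,j,1,\ldots,j)}(y,y')-1\big)-\big(w_j(y)-1\big)-\big(w_j(y')-1\big),
\]
so $\|(A\circ A)_+\|_u\le3\varepsilon_j$. By~\eqref{eq:odd}, $\|A\circ A\|_u\le6\varepsilon_j$, and in the same way $\|B\circ B\|_u\le6\varepsilon$. Now~\eqref{eq:even} gives $\|A\circ B\|_{u-1}\le6\varepsilon_j$. Since
\[
w_{j+1}-1=A\circ B+(w_j-1)+(W_{(j+1)}-1),
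\]
we conclude that $\|w_{j+1}-1\|_{u-2}\le8\varepsilon_j$.
\end{proof}

We will verify the hypotheses through high moments. For $W\ge0$ and integers $m\ge p\ge1$, the binomial theorem gives $W^m\ge\binom mp(W-1)_+^p$. As $\binom mp\ge(m/p)^p$, it follows that
\begin{equation}\label{eq:tail}
\|(W-1)_+\|_p\le\frac pm\,(\E W^m)^{1/p}.
\end{equation}

\subsection{Upper bound for fixed parts}

The density increments in~\cite{KLM,KL} shrink both sides of a bipartite graph. We cannot afford this, because shrinking all $r$ classes may destroy the assumption that the number of cliques is close to extremal. We shrink only the first $r-1$ classes, and we measure progress by an $\ell_P$-norm over the last class.

Let $k=r-1$. The first lemma refines Erd\H{o}s's argument, in the spirit of the blow-up counts in~\cite{BJL}. A \emph{box} is a set $U=U_1\times\dots\times U_k$ with all $U_i\subseteq V(G)$. For $\T\subseteq U\times V(G)$, the \emph{link} of a vertex $z$ is $\T_z=\{x\in U:(x,z)\in\T\}$.

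\begin{lemma}\label{lem:erdos}
Suppose that $r\ge3$ and $s_{r-1}\ge2$. There is a constant $C_0$ with the following property. Let $G$ be a $K_{s_1,\ldots,s_r}$-free graph on $n$ vertices, let $U$ be a box whose sides have size at least $n^{3/4}$, and let $\T\subseteq U\times V(G)$ be a set of ordered cliques. Let $i\in[k]$ and $\beta,\sigma\in(0,1]$. Suppose that $\bigcup_z\T_z$ has density at most $\sigma$ in $U$, and that the projection of each link to $U_i$ has density at most $\beta$. Then
\[
\sum_z\Big(\frac{|\T_z|}{|U|}\Big)^P\le C_0\,\beta\,(\sigma+n^{-1/2}).
\]
\end{lemma}

\begin{proof}
Choose $j\in[k]\setminus\{i\}$ and a permutation $(b_1,\ldots,b_k)$ of $(s_1,\ldots,s_k)$ with $b_j\ge2$. For each $l\in[k]$, sample $b_l$ vertices from $U_l$, uniformly and independently. Let $t_z$ be the probability that all $P$ transversals of the sample lie in $\T_z$, and let $\alpha_z=|\T_z|/|U|$.

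Suppose first that we sample $b_j$ vertices from $U_j$ and only one from each other side. The corresponding probability is the $b_j$-th moment of a function of the other coordinates. This function has mean $\alpha_z$, and its support has density at most $\beta$. By H\"older's inequality the moment is at least $\alpha_z^{b_j}/\beta^{b_j-1}\ge\alpha_z^{b_j}/\beta$. Increasing the other sample sizes one side at a time and using Jensen's inequality, we get
\begin{equation}\label{eq:tz}
t_z\ge(\alpha_z^{b_j}/\beta)^{P/b_j}\ge\alpha_z^P/\beta .
\end{equation}

We now bound $\sum_zt_z$. Consider a sample with no repeated vertex within a side. If all its transversals lie in one link, then it spans a copy of $K_{s_1,\ldots,s_k}$, so this happens for fewer than $s_r$ vertices $z$. Also, its first transversal lies in $\bigcup_z\T_z$. Hence such samples contribute at most $s_r\sigma$.

There are $Q=\sum_l\binom{b_l}2$ pairs of positions at which a repetition can occur. By Jensen's inequality, a given pair in $U_l$ contributes at most $t_z^{(b_l-1)/b_l}/|U_l|\le t_z^{1/2}n^{-3/4}$ to $t_z$. Since $Qt_z^{1/2}n^{-3/4}\le\frac12t_z+\frac12Q^2n^{-3/2}$, summing over $z$ yields
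\[
\sum_zt_z\le2s_r\sigma+Q^2n^{-1/2}.
\]
Together with~\eqref{eq:tz}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
If $r\ge4$ and $s_1=1$, then considering neighbourhoods gives
\[
\ex(n,K_r,K_{1,s_2,\ldots,s_r})\le n\cdot\ex(n,K_{r-1},K_{s_2,\ldots,s_r}).
\]
So we may assume that $r=3$ or $s_1\ge2$. In both cases $2k-2\le P$.

Fix $\eta>0$ such that $1/\eta$ is an integer and $\theta=2e^P\eta$ satisfies $3\cdot8^{k-1}\sqrt\theta\le1/4$. Let $d=c(\log n)^{1/3}$, where $c>0$ will be chosen small, and let $n$ be large. Put $M=e^{2Pd}$, choose an odd integer $p$ with $2\log M+2k\le p\le3\log M$, and set
\[
m=p/\eta,\qquad L=2Pm\log M=O(d^2).
\]
Constants implied by $O(\cdot)$ depend only on $s_1,\ldots,s_r$.

Suppose for a contradiction that $G$ is a $K_{s_1,\ldots,s_r}$-free graph with vertex set $V$ of size $n$ and with at least $n^{r-1/P}e^{-d}$ copies of $K_r$. For a box $U$, let $\psi_U(z)$ be the proportion of $x\in U$ for which $(x,z)$ is an ordered clique. Write $\psi_0=\psi_{V^k}$, and define
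\[
Z=\{z\in V:\psi_0(z)\le n^{-1/(2P)}\},\qquad\Psi(U)=\sum_{z\in Z}\psi_U(z)^P.
\]
We have $\sum_z\psi_0(z)\ge n^{1-1/P}e^{-d}$, while Lemma~\ref{lem:erdos} with $\beta=\sigma=1$ gives
\[
\sum_{z\notin Z}\psi_0(z)\le n^{(P-1)/(2P)}\sum_z\psi_0(z)^P\le2C_0n^{(1-1/P)/2}.
\]
Thus $Z$ carries at least half of the sum $\sum_z\psi_0(z)$, and H\"older's inequality gives $\Psi(V^k)\ge(e^{-d}/2)^P$.

Start with $U=V^k$ and repeat the following step for as long as possible: replace one side $U_i$ by a subset of relative density at least $e^{-L}$, in such a way that $\Psi$ is multiplied by more than $(1+\eta)^P$. By Lemma~\ref{lem:erdos}, $\Psi\le2C_0$ while all sides have size at least $n^{3/4}$. After $O(d)$ steps $\Psi$ would exceed this bound, and these steps shrink $|U|$ by a factor of at most $e^{O(d^3)}$. If $c$ is small enough, this factor is at most $n^{1/(4P)}$. Hence the process stops at a box $U$ with $|U|\ge n^{k-1/(4P)}$. Writing $\psi=\psi_U$ and $\Psi=\Psi(U)$, we have
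\begin{equation}\label{eq:box}
\Psi\ge(e^{-d}/2)^P\qquad\text{and}\qquad\psi(z)\le n^{-1/(4P)}\quad\text{for all }z\in Z.
\end{equation}

Discard from $Z$ the vertices with $\psi(z)=0$, and equip $Z$ with the probability measure $\nu(z)=\psi(z)^P/\Psi$. Each $U_i$ carries the uniform measure. Let $\mu$ be the law of $(x,z)$, where $z$ is drawn from $\nu$ and then $x\in U$ is drawn uniformly subject to $(x,z)$ being an ordered clique. Let $H_i$ be the density of the law of $(x_i,z)$ on $U_i\times Z$, and let $f$ be the density of the law of $x$ on $U$. Note that $\E_{x_i}H_i(x_i,z)=1$ for every $z$, and that $\E f=1$.

\begin{claim}\label{cl:bounded}
We have $\mu(f>M)=o(1)$, and $\mu(H_i>M)=o(1)$ for each $i\in[k]$.
\end{claim}

\begin{proof}
Let $\T\subseteq U\times Z$ be the set of ordered cliques in the event in question, and let $\alpha_z=|\T_z|/|U|$. By Markov's inequality, Lemma~\ref{lem:erdos} applies with $(\beta,\sigma)=(1,1/M)$ for the first event and with $(\beta,\sigma)=(1/M,1)$ for the second. In both cases $\sum_z\alpha_z^P\le2C_0/M$. By H\"older's inequality and~\eqref{eq:box},
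\[
\mu(\T)=\frac1\Psi\sum_{z\in Z}\psi(z)^{P-1}\alpha_z\le\Big(\frac{2C_0}{M\Psi}\Big)^{1/P}=O(e^{-d}).\qedhere
\]
\end{proof}

Let $g_i=H_i\one_{\{H_i\le M\}}$, and define $W_I$ by~\eqref{eq:W} on the spaces $Z,U_1,\ldots,U_k$. The next claim is a one-sided form of the sifting argument of~\cite{KM,KLM}.

\begin{claim}\label{cl:sift}
If $1\le|I|\le P$, then $\|(W_I-1)_+\|_p\le\theta$.
\end{claim}

\begin{proof}
Let $S\subseteq U_i$ have relative density at least $e^{-L}$, and let $U'$ be the box with $U_i$ replaced by $S$. Then $\E_{x\in S}H_i(x,z)=\psi_{U'}(z)/\psi(z)$. Since the process has stopped, this function of $z$ has $L^P(\nu)$-norm at most $1+\eta$. A smaller subset of $U_i$ can be enlarged to one of relative density between $e^{-L}$ and $2e^{-L}$. Decomposing a function $a\colon U_i\to[0,\infty)$ into its level sets, we therefore obtain
\begin{equation}\label{eq:onesided}
\big\|\E_xa(x)g_i(x,\cdot)\big\|_{L^P(\nu)}\le(1+\eta)\big(\E a+2e^{-L}\|a\|_\infty\big).
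\end{equation}

Let $I=(i_1,\ldots,i_t)$ and $0\le j<m$. For independent $z_1,\ldots,z_j$ drawn from $\nu$, put
\[
a_l(x)=\prod_{u=1}^jg_{i_l}(x,z_u)\le M^j\qquad(l\in[t]).
\]
Expanding the powers of $W_I$ gives
\[
\E W_I^j=\E_{z_1,\ldots,z_j}\prod_{l=1}^t\E a_l,\qquad
\E W_I^{j+1}=\E_{z_1,\ldots,z_j}\E_z\prod_{l=1}^t\E_x\big[a_l(x)g_{i_l}(x,z)\big].
\]
As $t\le P$, H\"older's inequality in $z$ and~\eqref{eq:onesided} yield
\[
\E W_I^{j+1}\le(1+\eta)^P\big(\E W_I^j+3^Pe^{-L}M^{Pm}\big)\le(1+\eta)^P\big(\E W_I^j+1/m\big).
\]
By induction on $j$, we get $\E W_I^m\le2(1+\eta)^{Pm}$. Now~\eqref{eq:tail} and $m=p/\eta$ give $\|(W_I-1)_+\|_p\le2\eta e^P=\theta$.
\end{proof}

It remains to remove the vertices of low degree. By Claim~\ref{cl:bounded}, $\E W_{(i)}=1-o(1)$, so Claim~\ref{cl:sift} implies $\E(1-W_{(i)})_+\le2\theta$. Therefore the complement in $U_i$ of
\[
X_i=\{x\in U_i:W_{(i)}(x)\ge1-\sqrt\theta\}
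\]
has density at most $2\sqrt\theta\le1/2$. Moreover,
\begin{equation}\label{eq:low}
\mu(x_i\notin X_i)\le\mu(H_i>M)+\E\big[W_{(i)}\one_{U_i\setminus X_i}\big]\le3\sqrt\theta\le\frac1{4k}.
\end{equation}

Replace each $U_i$ by $X_i$ with the uniform measure. This multiplies the norms in Claim~\ref{cl:sift} by at most $2^{P/p}\le2$. Since $2k-2\le P$, Lemma~\ref{lem:count} applies with $\varepsilon=3\sqrt\theta$. So $w=W_{(1,\ldots,k)}$ satisfies $\|w-1\|_{p-2k+2}\le1/4$ on $X=X_1\times\dots\times X_k$. By Markov's inequality, the proportion of $x\in X$ with $w(x)<1/2$ is at most $2^{-2\log M}=o(1/M)$.

By Claim~\ref{cl:bounded} and~\eqref{eq:low}, the set $\{x\in X:0<f(x)\le M\}$ has $\mu$-probability at least $3/4-o(1)$. Its density in $U$ is thus at least $(3/4-o(1))/M$. Consequently, at least a $1/(2M)$ proportion of $x\in U$ satisfy both $f(x)>0$ and $w(x)\ge1/2$.

Each such $x$ is an ordered $k$-clique. Also $g_i\le M$, and $g_i(x_i,z)>0$ only if $x_iz$ is an edge. Hence the vertices $z\in Z$ extending $x$ to an ordered $r$-clique have $\nu$-measure at least $w(x)/M^k\ge1/(2M^k)$. Averaging over $x\in U$ gives
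\[
\E_{z\sim\nu}\psi(z)\ge\frac1{4M^{k+1}}=n^{-o(1)},
\]
which contradicts~\eqref{eq:box}.
\end{proof}

\subsection{Upper bound for growing parts}

As in~\cite{FWZ}, we build the blow-up one vertex at a time. We track an operator norm in place of the number of copies of $F$. The use of operator norms to bound moments of codegrees follows Kelley and Lyu~\cite{KL}. Passing to an exact maximizer makes all degrees exactly regular, so that the loss in one step is linear in $1/m$, where $m$ is a parameter of order $s$.

Let $F$ have vertex set $[r]$, and let $G$ have vertex set $V$ of size $n$, with the uniform measure. For $x\in V^r$, let $T(x)=1$ if $x_ix_j\in E(G)$ for all $ij\in E(F)$, and let $T(x)=0$ otherwise. Fix an integer $m\ge2$ and put $q=m/(m-1)$. For a tuple $U=(U_1,\ldots,U_r)$ of subsets of $V$, define
\[
\Lambda(U)=\max\ \E_{x\in V^r}\Big[T(x)\prod_{i=1}^ra_i(x_i)\Big],
\]
where the maximum is over functions $a_i\colon V\to[0,\infty)$ supported on $U_i$ with $\|a_i\|_q\le1$.

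\begin{lemma}\label{lem:max}
Suppose that $\Lambda=\Lambda(U)>0$ is attained by $a_1,\ldots,a_r$. Let $\mu$ be the probability measure $\mu(x)=T(x)\prod_ia_i(x_i)/(\Lambda n^r)$, and let $\mu_1,\ldots,\mu_r$ be its marginals. For $J\subseteq[r]$, let $\rho_J$ be the density of the law of $(x_j)_{j\in J}$ with respect to $\prod_{j\in J}\mu_j$. Then the following hold.
\begin{enumerate}
\item[(a)] $\mu_i(v)=a_i(v)^q/n\le\Lambda^{-m}/n$ for all $i$ and $v$.
\item[(b)] $\|\rho_J\|_m\le1/\Lambda$ for all $J$.
\item[(c)] For $i\ne j$ and $b\colon V\to[0,\infty)$, we have $\big\|\E_{z\sim\mu_i}\rho_{\{i,j\}}(z,\cdot)\,b(z)\big\|_{L^m(\mu_j)}\le\|b\|_{L^q(\mu_i)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity, $\|a_i\|_q=1$ for all $i$. Let
\[
\Delta_i(v)=\one_{U_i}(v)\,\E\Big[T(x)\prod_{j\ne i}a_j(x_j)\,\Big|\,x_i=v\Big].
\]
Then $\Delta_i\le1$, because $\|a_j\|_1\le1$. The function $a_i$ maximizes $\E[a_i\Delta_i]$ subject to $\|a_i\|_q\le1$. The equality case of H\"older's inequality gives $\Lambda=\|\Delta_i\|_m$ and $a_i=(\Delta_i/\Lambda)^{m-1}$. Hence $n\mu_i=a_i\Delta_i/\Lambda=(\Delta_i/\Lambda)^m=a_i^q$, which proves (a).

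On the support of $\prod_i\mu_i$ we have $\rho_{[r]}=\Lambda^{-1}T\prod_ia_i^{1-q}$. Since $q+m(1-q)=0$, it follows that $\|\rho_{[r]}\|_m^m\le\Lambda^{-m}$. Every $\rho_J$ is a conditional expectation of $\rho_{[r]}$, so (b) follows.

Finally, let $b,b'\ge0$. Replacing $a_i$ by $a_ib$ and $a_j$ by $a_jb'$, maximality gives
\[
\E_\mu\big[b(x_i)b'(x_j)\big]\le\|a_ib\|_q\|a_jb'\|_q=\|b\|_{L^q(\mu_i)}\|b'\|_{L^q(\mu_j)}.
\]
By duality, this is (c).
\end{proof}

\begin{lemma}\label{lem:step}
There is a positive integer $C_1=C_1(r)$ with the following property. Suppose that $D\ge1$, $m\ge C_1D$, $n\ge e^{3Dm}$ and $\Lambda(U)\ge e^{-D}$. Then for every $i\in[r]$ there is $v\in U_i$ such that
\[
\Lambda(U')\ge e^{-C_1D/m}\Lambda(U),
\]
where $U'_j=U_j\cap N_G(v)$ if $ij\in E(F)$, and $U'_j=U_j\setminus\{v\}$ otherwise.
\end{lemma}

\begin{proof}
Constants implied by $O(\cdot)$ depend only on $r$, and we take $C_1$ large compared with them. We use the notation of Lemma~\ref{lem:max}. Let $J$ be the set of neighbours of $i$ in $F$. For $j\in J$, put $g_j(y,z)=\rho_{\{i,j\}}(z,y)$, where $y$ is distributed according to $\mu_j$ and $z$ according to $\mu_i$; we set $g_j=0$ outside the supports. Define $W_I$ by~\eqref{eq:W} for sequences $I$ from $J$. Each $g_j$ has mean $1$ in either variable when the other is fixed. In particular, $W_{(j)}=1$.

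\begin{claim}\label{cl:moment}
If $1\le|I|\le2r$, then $\E W_I^m\le e^{D|I|^2}$.
\end{claim}

\begin{proof}
We use induction on $|I|$, the case $|I|=1$ being clear. Let $I=(I',j)$ with $I'=(j_1,\ldots,j_t)$. Fix $y=(y_1,\ldots,y_t)$, and put
\[
b(z)=\prod_{l=1}^tg_{j_l}(y_l,z),\qquad Y(y)=\prod_{l=1}^t\|g_{j_l}(y_l,\cdot)\|_m.
\]
Then $\|b\|_1=W_{I'}(y)$, and $\|b\|_2\le Y(y)$ by H\"older's inequality, as $2t\le m$. Lemma~\ref{lem:max}(c) and interpolation give
\[
\|W_I(y,\cdot)\|_m^m\le\|b\|_q^m\le\|b\|_1^{m-2}\|b\|_2^2\le W_{I'}(y)^{m-2}\,Y(y)^2.
\]
The $y_l$ are independent, so $\|Y\|_m\le e^{Dt}$ by Lemma~\ref{lem:max}(b). Averaging over $y$ and applying H\"older's inequality, we obtain
\[
\E W_I^m\le(\E W_{I'}^m)^{1-2/m}e^{2Dt}\le e^{D(t+1)^2}.\qedhere
\]
\end{proof}

Choose an odd integer $p$ with $D+2r\le p\le D+2r+2$. By Claim~\ref{cl:moment} and~\eqref{eq:tail}, we have $\|(W_I-1)_+\|_p=O(D/m)$ whenever $|I|\le2r$. Let
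\[
w\big((x_j)_{j\in J}\big)=\E_{z\sim\mu_i}\prod_{j\in J}g_j(x_j,z).
\]
Lemma~\ref{lem:count} shows that $\|w-1\|_u=O(D/m)$ for $u=D+2$. (If $J$ is empty, then $w=1$.) By interpolation and Lemma~\ref{lem:max}(b),
\[
\|\rho_J\|_{u/(u-1)}\le\|\rho_J\|_1^{1-2/u}\|\rho_J\|_2^{2/u}\le e^{2D/u}\le e^2.
\]
Therefore
\begin{equation}\label{eq:muw}
\E_\mu w\ge1-\|\rho_J\|_{u/(u-1)}\|w-1\|_u\ge1-O(D/m).
\end{equation}

For $v$ in the support of $\mu_i$, let $U^v$ be obtained from $U$ by intersecting $U_j$ with $N_G(v)$ for each $j\in J$. The function $a_jg_j(\cdot,v)$ is supported on $U_j^v$. Using it in place of $a_j$ for each $j\in J$, we get
\[
\Lambda(U)\,\E_\mu\prod_{j\in J}g_j(x_j,v)
\le\Lambda(U^v)\prod_{j\in J}\|g_j(\cdot,v)\|_{L^q(\mu_j)}
\le\Lambda(U^v)\prod_{j\in J}\|g_j(\cdot,v)\|_{L^2(\mu_j)}^{2/m}.
\]
Now average over $v\sim\mu_i$. The left side becomes $\Lambda(U)\,\E_\mu w$. By H\"older's inequality, the last product has mean at most $\prod_{j\in J}\|g_j\|_2^{2/m}\le e^{2rD/m}$. By~\eqref{eq:muw}, some $v\in U_i$ therefore satisfies
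\[
\Lambda(U^v)\ge e^{-O(D/m)}\Lambda(U)\ge e^{-2D}.
\]

Finally, we delete $v$ from all the sets. Apply Lemma~\ref{lem:max}(a) to a maximizer for $U^v$. Each of its marginals gives $v$ mass at most $e^{2Dm}/n\le1/m$. Setting all the maximizing functions to zero at $v$ then shows that $\Lambda(U')\ge(1-r/m)\Lambda(U^v)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
At the cost of doubling $C$, we may increase $s$ and assume that $s\ge\log(1/\gamma)$. Put $D=2\log(1/\gamma)$ and $m=2C_1rs$. Then $D\ge1$ and $m\ge C_1D$. Moreover $n\ge e^{3Dm}$, provided that $n\ge\gamma^{-12C_1rs}$.

Start with $U=(V,\ldots,V)$. Constant functions show that $\Lambda(U)\ge\gamma$. Apply Lemma~\ref{lem:step} repeatedly, $s$ times for each $i\in[r]$. Throughout these $rs$ steps,
\[
\Lambda\ge\gamma\,e^{-rsC_1D/m}=\gamma^2=e^{-D},
\]
so the lemma always applies. Each selected vertex is deleted from all the sets, so the $rs$ selected vertices are distinct. If $ij\in E(F)$, then every vertex selected for $i$ is adjacent to every vertex selected for $j$, since the later of the two is chosen from the neighbourhood of the earlier. Thus the selected vertices span a copy of $F[s]$.
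\end{proof}

\subsection{Lower bound}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Take a random graph on $n$ vertices with edge probability $\pi=n^{-4/((r-1)s)}$. The expected number of $r$-cliques is $\binom nrn^{-2r/s}$, and the probability that the graph contains $K_r[s]$ is at most $n^{rs}\pi^{\binom r2s^2}=n^{-rs}$. Hence
\[
\binom nrn^{-2r/s}\le\ex(n,K_r,K_r[s])+\binom nrn^{-rs}.
\]
Since $s\ge2$, the last term is at most half of the left side.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:fixed} does not give a power saving. In particular, the question from~\cite{BJL} of whether $\ex(n,K_3,K_{1,2,2})\ge n^{5/2-o(1)}$ remains open. By~\cite{Goenka} and Theorem~\ref{thm:fixed}, for large $n$ we have
\[
n^{2.0002}\le\ex(n,K_3,K_{1,2,2})\le n^{5/2}\exp\big(-c(\log n)^{1/3}\big).
\]

The limits of both theorems have the same source. To control $W_I$ on a set of density $e^{-d}$, we need its moments of order at least $d$. In Theorem~\ref{thm:fixed} this makes each of the $O(d)$ increments cost a factor of $e^{O(d^2)}$, which explains the exponent $1/3$. In Theorem~\ref{thm:blowup} it forces $m$ to be at least of order $\log(1/\gamma)$, which explains the condition $s\ge\sqrt{\log n}$ in~\eqref{eq:tight}. Removing that condition would give a power saving over~\eqref{eq:BJL} for all sufficiently large equal parts.

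\begin{problem}
For each $r\ge3$, is there $c>0$ such that
\[
\ex(n,K_r,K_{s,\ldots,s})\le n^{r-c/s}
\]
for every fixed $s\ge2$ and all sufficiently large $n$?
\end{problem}

\end{document}
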